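# Packing Steiner trees and connectors with edge-connectivity $3k+O(\log^2 k)$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kriesell conjectured that a $2k$-edge-connected set of terminals is spanned by $k$ edge-disjoint Steiner trees. West and Wu conjectured that connectivity $3k$ gives $k$ edge-disjoint *connectors*, which are more restrictive objects. The best known sufficient connectivities were $5k+4$ and $6k+6$ respectively, both due to DeVos, McDonald and Pivotto. We prove that $3k+O(\log^2k)$ suffices for both problems. For connectors the constant $3$ is optimal. So the West–Wu conjecture, whose exact form is known to fail, holds asymptotically. The main tool is an additive rounding lemma for matroids, derived from the recursive densest-subgraph contraction of Byrka, Grandoni and Traub.

## 1. Introduction

Graphs are finite and may have parallel edges. Let $G$ be a graph with vertex set $V$, and let $S\subseteq V$ be a set of at least two *terminals*. The other vertices are *Steiner vertices*. For $X\subseteq V$, let $\delta(X)$ be the set of edges with exactly one end in $X$, and let $d(X)=|\delta(X)|$. For an integer $\lambda$, the set $S$ is *$\lambda$-edge-connected* if $d(X)\ge\lambda$ whenever $X$ contains some but not all terminals.

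A *Steiner tree* is a subtree of $G$ containing $S$. A *connector* is a union of edge-disjoint paths with ends in $S$ such that replacing each path by an edge between its ends gives a connected graph on $S$. Every connector contains a Steiner tree.

Let $t(k)$ be the least $\lambda$ such that every $\lambda$-edge-connected terminal set has $k$ edge-disjoint Steiner trees. Define $c(k)$ in the same way for connectors. Then $t(k)\le c(k)$.

### Previous results

Kriesell [10] conjectured that $t(k)\le 2k$. This would extend the Tutte–Nash-Williams theorem on spanning trees. Frank, Király and Kriesell [6] showed that connectivity $3k$ suffices when no two Steiner vertices are adjacent. The bounds for general graphs are as follows.

| | Steiner trees | Connectors |
|---|---|---|
| Lau [11] | $26k$, later $24k$ | |
| West and Wu [14] | $6.5k$ | $10k$ |
| DeVos, McDonald and Pivotto [4] | $5k+4$ | $6k+6$ |
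| **This paper** | $3k+O(\log^2k)$ | $3k+O(\log^2k)$ |

To our knowledge the bounds of [4] had not been improved; see [15] for a recent account of the Steiner tree bounds.

West and Wu showed that $c(k)\ge 3k$ and conjectured equality. Čada, Kabela, Kaiser and Vrána [2] disproved the exact conjecture by showing that $c(k)>3k$ for infinitely many $k$. This left open the growth rate of $c(k)$, which was known only to lie between $3$ and $6$.

### New results

**Theorem 1.** *Let $S$ be $\lambda$-edge-connected in $G$, and let $D\ge2$ be an even integer. Then $G$ contains at least*
$$\left\lfloor (1-2^{-D})\frac{\lambda}{3}\right\rfloor-D^2-1$$
*edge-disjoint connectors. They can be found in polynomial time.*

**Corollary 2.** *For every $k\ge1$,*
$$t(k)\le c(k)\le\min\left\{\,4k+20,\ \ 3k+3(\log_2k+2)^2+12\,\right\}.$$
*In particular, $\lim_{k\to\infty}c(k)/k=3$.*

This settles the growth rate of $c(k)$. It also lowers the leading constant in Kriesell's problem from $5$ to $3$. The bound improves on [4] for all $k\ge8$ for connectors, and for all $k\ge17$ for Steiner trees. We do not prove Kriesell's conjecture itself, and we do not decide whether $c(k)-3k$ is bounded.

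### Method

Byrka, Grandoni and Traub [1] round a fractional Steiner forest $x$ as follows. After splitting off, they take a vertex set $W$ maximizing $x(E[W])/(|W|-1)$. By maximality, a rescaling of $x$ on $W$ is a fractional spanning tree. They buy a tree on $W$, contract $W$, and recurse. Thus a single global density estimate at each step is all they need. Chekuri and Shepherd [3] had earlier combined splitting-off with contraction to pack forests in Eulerian graphs.

We apply this recursion to the part of a fractional solution that survives every remaining rounding decision. At an extreme point, this part has almost full density. The result is a rounding lemma with an additive loss (Section 2).

Like [4, 11, 14], we decompose the graph along minimum terminal cuts (Section 3). Those papers extend a packing across one cut at a time. We instead describe a single random path system that gives $\lambda/3$ fractional spanning trees in every piece at once. We truncate it so that each random choice has little influence (Section 4), and then fix the choices using the rounding lemma (Section 5).

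The existence proof uses Menger's theorem and two other classical results.

**Mader's theorem [13].** *In a loopless graph, let $v$ be a vertex of degree $2$ or at least $4$ that is not incident with a cut edge. Then there are edges $uv$ and $vw$ whose replacement by an edge $uw$ preserves the local edge-connectivity between any two vertices other than $v$.*

**Edmonds' theorem [5].** *A matroid on $E$ with rank function $r$ has $k$ disjoint bases if and only if $|E\setminus A|\ge k(r(E)-r(A))$ for all $A\subseteq E$.*

## 2. Rounding by densest-set contraction

Let $M$ be a matroid on $E$ with rank function $r$, and let $\mu\ge0$. For a vector $w$, write $w(A)=\sum_{e\in A}w_e$. Call $w\in\mathbb R_{\ge0}^E$ *$\mu$-spanning* if
$$w(E\setminus A)\ge\mu\,\bigl(r(E)-r(A)\bigr)\qquad\text{for all }A\subseteq E.\tag{1}$$
This property is preserved when $w$ increases or $\mu$ decreases.

Suppose the incidence vector of a set $B$ is $k$-spanning, where $k\ge1$ is an integer. Taking $A=B$ shows that $r(B)=r(E)$. Edmonds' theorem, applied to $M|B$, then shows that $B$ contains $k$ disjoint bases of $M$.

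When we speak of a vector in a minor of $M$, we mean its restriction to the ground set of that minor. Part (c) of the next lemma is the matroid form of the densest-subgraph argument of [1].

**Lemma 3.** *Let $w\in\mathbb R^E_{\ge0}$ and $F\subseteq E$.*

*(a) If $w$ is $\mu$-spanning in $M$, then it is $\mu$-spanning in $M/F$.*

*(b) If $w$ is $\mu$-spanning in both $M|F$ and $M/F$, then it is $\mu$-spanning in $M$.*

*(c) Suppose that $M$ is loopless, that $w(E)\ge\mu\,r(E)$, and that $F$ maximizes $w(F)/r(F)$ among nonempty sets. Then $w$ is $\mu$-spanning in $M|F$.*

*Proof.* (a) The required inequalities are those of (1) with $A\supseteq F$.

(b) For $A\subseteq E$, the hypotheses and submodularity give
$$\begin{aligned}
w(E\setminus A)&=w(F\setminus A)+w(E\setminus(F\cup A))\\
&\ge\mu\bigl(r(F)-r(F\cap A)+r(E)-r(F\cup A)\bigr)\ \ge\ \mu\bigl(r(E)-r(A)\bigr).
\end{aligned}$$

(c) Let $\rho=w(F)/r(F)$, so that $\rho\ge\mu$. For $A\subseteq F$ we have $w(A)\le\rho\,r(A)$. Hence $w(F\setminus A)\ge\rho\,(r(F)-r(A))$. ∎

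Write $a^+$ for the coordinatewise positive part of a vector $a$.

**Lemma 4 (rounding lemma).** *Let $K\ge s\ge0$. Let $\Omega_1,\dots,\Omega_m$ be finite nonempty subsets of $\mathbb R^E_{\ge0}$ such that*
$$\|(a-b)^+\|_1\le s\qquad\text{for all }i\text{ and all }a,b\in\Omega_i.$$
*Suppose there are points $y_i\in\operatorname{conv}\Omega_i$ whose sum is $K$-spanning. Then there are $a_i\in\Omega_i$ whose sum is $(K-s)$-spanning.*

*Proof.* We use induction on $|E|$. The case $E=\emptyset$ is trivial. Deleting a loop of $M$ does not change whether a nonnegative vector is $\mu$-spanning. So we may assume that $M$ is loopless and $E\neq\emptyset$.

*Step 1: an extreme point has small support.* Consider vectors $p=(p_{i,a})$ consisting of one probability distribution on each $\Omega_i$. Put
$$y(p)=\sum_i\sum_{a\in\Omega_i}p_{i,a}\,a.$$
The vectors $p$ for which $y(p)$ is $K$-spanning form a nonempty polytope $Q$. Let $p$ be a vertex of $Q$, let $y=y(p)$, and let $\Omega_i'=\{a\in\Omega_i:p_{i,a}>0\}$. We claim that
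$$\sum_i\bigl(|\Omega_i'|-1\bigr)\le r(E).\tag{2}$$

The function $A\mapsto y(E\setminus A)-K(r(E)-r(A))$ is submodular and nonnegative, and it vanishes at $E$. Call its zeros *binding*. Binding sets are closed under union and intersection. Take a maximal chain $A_0\subsetneq\dots\subsetneq A_h=E$ of binding sets, and put $C_j=A_j\setminus A_{j-1}$.

Let $A$ be binding. By maximality of the chain, $A\supseteq A_0$. Likewise the binding set $A_{j-1}\cup(A\cap A_j)$ equals $A_{j-1}$ or $A_j$. Therefore $E\setminus A$ is a union of sets $C_j$. Moreover,
$$y(C_j)=K\bigl(r(A_j)-r(A_{j-1})\bigr),$$
so $y(C_j)>0$ for at most $r(E)$ indices $j$.

Suppose that (2) fails. By counting dimensions, there is a nonzero vector $q$, supported on the support of $p$, such that

- $\sum_a q_{i,a}=0$ for every $i$, and
- $\sum_{i,a}q_{i,a}\,a(C_j)=0$ for every $j$ with $y(C_j)>0$.

If $y(C_j)=0$, then all vectors in all the sets $\Omega_i'$ vanish on $C_j$, so the second equation holds for this $j$ too. Moving along $q$ therefore preserves every binding constraint. Hence $p\pm\varepsilon q\in Q$ for small $\varepsilon>0$, which is impossible at a vertex. This proves (2).

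*Step 2: the guaranteed part is dense.* Let $z_i$ be the coordinatewise minimum of the vectors in $\Omega_i'$, and let $z=\sum_i z_i$. For $a\in\Omega'_i$ we have, coordinatewise,
$$a-z_i\le\sum_{b\in\Omega_i'\setminus\{a\}}(a-b)^+.$$
So $a(E)-z_i(E)\le s(|\Omega_i'|-1)$. Average this with the weights $p_{i,a}$ and sum over $i$. By (2),
$$z(E)\ge y(E)-s\,r(E)\ge(K-s)\,r(E).$$

*Step 3: contract a densest set.* Let $F\ne\emptyset$ maximize $z(F)/r(F)$. By Lemma 3(c), $z$ is $(K-s)$-spanning in $M|F$. By Lemma 3(a), $y$ is $K$-spanning in $M/F$.

Apply the induction hypothesis to $M/F$ and the restrictions of the sets $\Omega_i'$. We obtain $a_i\in\Omega_i'$ such that $w=\sum_i a_i$ is $(K-s)$-spanning in $M/F$. Since $w\ge z$, it is also $(K-s)$-spanning in $M|F$. Lemma 3(b) completes the proof. ∎

Step 1 is the standard chain argument of iterative rounding; compare [12]. For a direct sum of rank-one matroids, Lemma 4 is a variant of the rounding theorem of Karp et al. [9].

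## 3. The structure of a minimal graph

We now begin the proof of Theorem 1. The theorem is vacuous for $\lambda<3$, so assume $\lambda\ge3$.

### 3.1 Reduction

Fix a terminal $s_0$. Call $X\subseteq V\setminus\{s_0\}$ *tight* if it contains a terminal and $d(X)=\lambda$. We may assume the following.

**(R1)** Every edge lies in $\delta(X)$ for some tight set $X$.

**(R2)** Every Steiner vertex has degree $3$.

To see this, delete edges as long as $S$ stays $\lambda$-edge-connected, and delete isolated Steiner vertices. Then (R1) holds, and in particular there are no loops.

There are no cut edges either. By Menger's theorem, an edge of a tight cut lies on one of $\lambda\ge2$ edge-disjoint paths between two terminals, so it lies on a cycle.

If some Steiner vertex now has degree other than $3$, apply Mader's theorem to it and start again. Each operation decreases the total number of vertices and edges, so the process ends. Edge-disjoint paths in the reduced graph lift to edge-disjoint trails with the same ends in the original graph, and these trails contain paths. Hence edge-disjoint connectors lift as well.

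### 3.2 A laminar family

Two sets $X,Y$ *overlap* if $X\cap Y$, $X\setminus Y$ and $Y\setminus X$ are all nonempty. A family is *laminar* if no two of its members overlap. The following uncrossing argument is standard; compare [8].

**Lemma 5.** *There is a laminar family $\mathcal L$ of tight sets such that every edge lies in $\delta(X)$ for some $X\in\mathcal L$.*

*Proof.* Let $\mathcal L$ be a laminar family of tight sets, initially empty, and let $e$ be an edge that it does not cover. We show that $\mathcal L$ can be extended to cover $e$.

By (R1) there is a tight set $X$ with $e\in\delta(X)$. Suppose $X$ overlaps some $Y\in\mathcal L$. Write $d(A,B)$ for the number of edges between disjoint sets $A$ and $B$. The following identities hold edge by edge:
$$\begin{aligned}
d(X)+d(Y)&=d(X\cap Y)+d(X\cup Y)+2\,d(X\setminus Y,\ Y\setminus X),\\
d(X)+d(Y)&=d(X\setminus Y)+d(Y\setminus X)+2\,d(X\cap Y,\ V\setminus(X\cup Y)).
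\end{aligned}$$

If $X\cap Y$ contains a terminal, the first identity shows that $X\cap Y$ and $X\cup Y$ are tight and that its last term is zero. Otherwise $X\setminus Y$ and $Y\setminus X$ both contain terminals. Then the second identity shows that they are tight and that its last term is zero. In either case, one of the two new tight sets, say $X'$, has $e\in\delta(X')$.

The set $X'$ does not overlap $Y$. Consider any $Z\in\mathcal L$ that does not overlap $X$. It overlaps neither $X$ nor $Y$. So it either contains $X\cup Y$ or lies within one of
$$X\cap Y,\qquad X\setminus Y,\qquad Y\setminus X,\qquad V\setminus(X\cup Y).$$
Thus $Z$ does not overlap $X'$.

It follows that $X'$ overlaps fewer members of $\mathcal L$ than $X$ does. Repeating the step gives a tight set that covers $e$ and can be added to $\mathcal L$. ∎

Fix such a family $\mathcal L$, and let
$$\mathcal F=\mathcal L\cup\{V\}\cup\{\{v\}:v\in S\}.$$
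This family is laminar, and each of its members contains a terminal. Its non-singleton members are called *nodes*. Every node $X$ satisfies $d(X)\le\lambda$.

The *children* of a node $X$ are the maximal members of $\mathcal F$ properly contained in $X$. The *home* of a Steiner vertex is the smallest node containing it. Thus $X$ is the disjoint union of its children and the Steiner vertices with home $X$.

By Lemma 5, no edge joins two Steiner vertices with the same home. So each edge at a Steiner vertex $v$ with home $X$ is of one of two kinds:

- an *up edge* of $v$, whose other end is outside $X$;
- a *down edge* of $v$, whose other end is in a child of $X$.

**A Steiner vertex has at most one up edge.** Otherwise its home $X$ would be tight, and $X\setminus\{v\}$ would contain a terminal and satisfy $d(X\setminus\{v\})\le\lambda-2+1<\lambda$.

Call a Steiner vertex *inner* if it has one up edge and two down edges. Call it an *apex* if it has three down edges.

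Now let $e$ be any edge, and let $X$ be the smallest node containing both of its ends. Exactly one of the following holds.

- The ends of $e$ lie in different children of $X$. We call $e$ a *cross edge at $X$*, and say that $e$ is its own *owner*.
- The edge $e$ is a down edge of a unique Steiner vertex, whose home is $X$. We call that vertex the *owner* of $e$.

In both cases the definitions give the following fact.

$(\ast)$ *If an end $w$ of $e$ is a Steiner vertex lying in a child $Y$ of $X$, then the home of $w$ is contained in $Y$, and $e$ is the up edge of $w$.*

### 3.3 The link matroid

For each node $X$ we define a multigraph $H_X$ whose vertices are the children of $X$. Its edges are called *links*. Each link has one or two *defining edges* in $G$, and a weight $y$.

- Each cross edge at $X$ defines a link of weight $2/3$. The link joins the children that contain the ends of the edge.
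- For each Steiner vertex with home $X$, each pair of its down edges defines a link of weight $1/3$. The link joins the children that these two edges enter.

So an inner vertex has one link and an apex has three. Let $M$ be the direct sum of the cycle matroids of the graphs $H_X$.

**Lemma 6.** *Each $H_X$ is connected, and $y$ is $(\lambda/3)$-spanning in $M$.*

*Proof.* Partition the children of a node $X$ into $p\ge2$ classes. Call a link of $H_X$ *crossing* if it joins different classes. Let $\alpha$, $\beta$ and $\gamma$ be the numbers of crossing links that come from cross edges, apexes and inner vertices respectively.

Let $U_i$ be the union of the children in class $i$, together with every Steiner vertex with home $X$ that has at least two down edges into this union. The sets $U_i$ are disjoint, and each contains a terminal. Hence $\sum_i d(U_i)\ge p\lambda$.

The contributions to this sum are as follows.

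- The cross edges at $X$ contribute $2\alpha$.
- The down edges of an apex with home $X$ contribute $0$, $2$ or $3$, according as they enter one, two or three classes. In each case this is the number of its crossing links. The total is $\beta$.
- The down edges of an inner vertex with home $X$ contribute $2$ if its link is crossing, and $0$ otherwise. The total is $2\gamma$.
- Each edge of $\delta(X)$ contributes at most $1$. The up edge of an inner vertex with a crossing link contributes $0$, because that vertex lies in no $U_i$. The total is at most $d(X)-\gamma$.

No other edge contributes. Since $d(X)\le\lambda$, we get $p\lambda\le\lambda+2\alpha+\beta+\gamma$. So the total weight of the crossing links is
$$\frac{2\alpha+\beta+\gamma}{3}\ \ge\ \frac{\lambda}{3}\,(p-1).\tag{3}$$
In particular, $H_X$ is connected.

Now let $A$ be any set of links. For each node $X$, apply (3) to the partition of the vertices of $H_X$ into the components formed by the links of $A$. The crossing links are not in $A$. Summing over all nodes gives (1) for $w=y$ and $\mu=\lambda/3$. ∎

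## 4. From links to paths

### 4.1 Settings

A *site* is a cross edge or a Steiner vertex. The *parent* of an inner vertex is the owner of its up edge. Cross edges and apexes have *level* $0$. The level of an inner vertex is one more than the level of its parent. This is well defined, because by $(\ast)$ a parent that is a vertex has a strictly larger home.

A *setting* consists of one choice at every site:

- each Steiner vertex *marks* exactly one of its down edges;
- each cross edge is either marked or unmarked.

Given a setting, we define *idle* edges by induction on the level of the owner:

- an edge whose owner has level $0$ is idle if and only if it is marked;
- a down edge of an inner vertex $v$ is idle if and only if it is marked and the up edge of $v$ is not idle.

Every Steiner vertex is then incident with exactly one idle edge.

A link is *active* if none of its defining edges is idle. Thus each site has at most one active link. The link of an inner vertex is active if and only if the up edge of that vertex is idle.

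**Lemma 7.** *If the active links of some setting contain $k$ disjoint bases of $M$, then $G$ has $k$ edge-disjoint connectors.*

*Proof.* Take an active link of $H_X$ joining distinct children $Y$ and $Y'$. Its defining edges form a path from $Y$ to $Y'$. We extend this path at both ends.

Suppose the current end $w$ is a Steiner vertex. By $(\ast)$ we reached $w$ along its up edge, and this edge is not idle. Hence exactly one down edge of $w$ is not idle, and we append it. The homes of the successive Steiner vertices strictly decrease and stay inside $Y$ or $Y'$ respectively. We therefore obtain a path from a terminal in $Y$ to a terminal in $Y'$.

These paths are edge-disjoint. An appended edge is owned by an inner vertex whose link is inactive, so it is not a defining edge of any active link. Its predecessor in the construction is determined: it is the up edge of its owner. Tracing back from any edge of a path thus leads to a unique defining edge of an active link. That edge belongs to only one active link.

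A basis $B$ of $M$ consists of one spanning tree of each $H_X$. Replace the path of each link of $B$ by an edge between its ends. We claim that, for each $X\in\mathcal F$, the edges coming from nodes contained in $X$ connect $S\cap X$. This is trivial for singletons. For a node $X$, the terminals within each child are connected by induction, and the spanning tree of $H_X$ connects the children to one another.

Taking $X=V$ shows that the paths of $B$ form a connector. Disjoint bases give edge-disjoint connectors. ∎

### 4.2 A random setting and its truncation

Make the choices at all sites independently. Each Steiner vertex marks a uniformly random down edge, and each cross edge is marked with probability $1/3$.

**Every edge is then idle with probability $1/3$.** This is clear if its owner has level $0$. Now let the owner be an inner vertex $v$. Whether the up edge of $v$ is idle depends only on the choices at proper ancestors of $v$. So, by induction, each down edge of $v$ is idle with probability $\frac12\cdot\frac23=\frac13$.

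It follows that each link $\ell$ is active with probability exactly $y_\ell$. We cannot yet apply Lemma 4, because a single choice can affect arbitrarily many links. To prevent this, we discard a small fraction of the active links.

For an inner vertex $v$, put $v_0=v$. As long as $v_i$ is inner, let $e_i$ be its up edge and let $v_{i+1}$ be its parent. Call $v$ *remote* in a setting if $v_1,\dots,v_D$ exist and are all inner, and $e_0,\dots,e_{D-1}$ are all marked.

A link is *good* if it is active and is not the link of a remote vertex. Let $x(\sigma)$ be the incidence vector of the good links in the setting $\sigma$.

We also assign to each link a set of sites, called its *scope*:

- the scope of a link of a level-$0$ site consists of that site;
- the scope of the link of an inner vertex $v$ consists of those of $v_1,\dots,v_D$ that exist.

The scope does not depend on the setting. The sites in a scope have distinct levels modulo $D$.

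**Lemma 8.**

*(a) $\mathbb E[x]\ge(1-2^{-D})\,y$.*

*(b) Each coordinate $x_\ell$ is determined by the choices in the scope of $\ell$.*

*(c) Let $\sigma$ and $\sigma'$ be settings that differ only at one site $g$. Then $\|(x(\sigma)-x(\sigma'))^+\|_1$ is at most $D$ if $g$ is an inner vertex, and at most $D+1$ otherwise.*

*Proof.* We use the following consequence of the definition of idle edges:
$$\text{if $v_{i+1}$ is inner and $e_i$ is marked, then exactly one of $e_i,\ e_{i+1}$ is idle.}\tag{4}$$

(a) We need only consider the link of an inner vertex $v$ for which $v_1,\dots,v_D$ exist and are inner. The event that $v$ is remote has probability $2^{-D}$, and it depends only on the choices at $v_1,\dots,v_D$.

Suppose $v$ is remote. Since $D$ is even, (4) shows that $e_0$ is idle if and only if $e_D$ is idle. The event that $e_D$ is idle has probability $1/3$, and it depends only on the choices at proper ancestors of $v_D$. So the link of $v$ is active but not good with probability $2^{-D}/3$.

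(b) This is clear for links of level-$0$ sites. For an inner vertex $v$, use the following *inspection*. Examine $e_0,e_1,\dots,e_{D-1}$ in order. Stop at the first edge $e_i$ that is unmarked or whose owner has level $0$.

If the inspection stops at $e_i$, then $v$ is not remote, and $e_i$ is idle if and only if it is marked. Repeated use of (4) then determines whether $e_0$ is idle. If the inspection does not stop, then $v$ is remote and its link is not good. In both cases, only marks chosen by sites in the scope are examined.

(c) Among the links of level-$0$ sites, only those of $g$ can change, and at most one of these is good in $\sigma$. It remains to show that at most $D$ links of inner vertices are good in $\sigma$ but not in $\sigma'$.

Call an inner vertex *affected* if its up edge is marked in exactly one of $\sigma$ and $\sigma'$. At most two vertices are affected. Indeed, if $g$ is a cross edge, only its two ends can be affected. If $g$ is a vertex, only the other ends of its old and new marked edges can be affected.

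For an affected vertex $w_0$, form a chain $w_0,w_1,\dots$ by repeatedly following the down edge marked in $\sigma$, until a terminal is reached.

Suppose the link of an inner vertex $v$ is good in $\sigma$ but not in $\sigma'$. Then the inspection of $v$ in $\sigma$ examines an edge $e_i$, with $i<D$, whose mark differs in the two settings. So $v_i$ is affected, and $e_0,\dots,e_{i-1}$ are marked in $\sigma$. Hence $v$ is among the first $D$ vertices of the chain starting at $v_i$.

By (4), two consecutive vertices of a chain cannot both have active links in $\sigma$. So each of the at most two chains accounts for at most $D/2$ such vertices $v$. ∎

## 5. Proofs of the main results

### Proof of Theorem 1

Let $K_0=(1-2^{-D})\lambda/3$ and $k=\lfloor K_0\rfloor-D^2-1$. We may assume that $k\ge1$. Define
$$\Delta_0=D+1,\qquad \Delta_1=\dots=\Delta_{D-1}=D,\qquad K_{j+1}=K_j-\Delta_j.$$
Then $K_D=K_0-D^2-1\ge k$. In particular, $K_j\ge\Delta_j$ for all $j<D$.

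We fix the setting in $D$ rounds. In round $j\in\{0,\dots,D-1\}$ we fix the choices at the set $\Gamma_j$ of sites whose level is congruent to $j$ modulo $D$. Let $x^{(j)}$ be the expectation of $x$, conditioned on the choices fixed before round $j$. We maintain the invariant
$$x^{(j)}\text{ is }K_j\text{-spanning in }M.$$
It holds for $j=0$ by Lemmas 6 and 8(a).

Consider round $j$. For $g\in\Gamma_j$, let $\Lambda_g$ be the set of links whose scope contains $g$. These sets are pairwise disjoint, because a scope contains at most one site of $\Gamma_j$. We define two kinds of vectors on the links.

- For each possible choice $o$ at $g$, the vector $a_{g,o}$ is zero outside $\Lambda_g$. On $\Lambda_g$ it equals the expectation of $x$, conditioned on the earlier rounds and on the choice $o$ at $g$.
- The vector $a_\ast$ is zero on $\bigcup_g\Lambda_g$, and it equals $x^{(j)}$ elsewhere.

By Lemma 8(b) and independence, fixing choices $(o_g)_{g\in\Gamma_j}$ gives
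$$x^{(j+1)}=a_\ast+\sum_{g\in\Gamma_j}a_{g,o_g}.$$
Before these choices are fixed, we have
$$x^{(j)}=a_\ast+\sum_{g\in\Gamma_j}\sum_o\Pr[g\text{ chooses }o]\;a_{g,o}.$$

Let $o$ and $o'$ be two choices at $g$. Couple the two conditioned settings so that they agree at every other site. Lemma 8(c) and the convexity of $u\mapsto\|u^+\|_1$ give
$$\|(a_{g,o}-a_{g,o'})^+\|_1\le\Delta_j.$$

Apply Lemma 4 with $K=K_j$ and $s=\Delta_j$, to the singleton $\{a_\ast\}$ and the sets $\{a_{g,o}: o\text{ a choice at }g\}$ for $g\in\Gamma_j$. It provides choices $o_g$ for which $x^{(j+1)}$ is $K_{j+1}$-spanning. This maintains the invariant.

After the last round we have a complete setting $\sigma$, and $x(\sigma)=x^{(D)}$ is $k$-spanning. By Edmonds' theorem, the good links contain $k$ disjoint bases of $M$. Good links are active, so Lemma 7 gives $k$ edge-disjoint connectors.

*Running time.* The reduction and the family $\mathcal L$ require polynomially many minimum-cut computations. Since $k\ge1$, we have $D^2\le\lambda\le|E(G)|$. Each conditional expectation is computed by following the inspection in Lemma 8 through at most $D$ sites.

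In Lemma 4, separation over $Q$ is submodular function minimization. So a vertex of $Q$ can be found by the ellipsoid method [7]. The polytopes in the recursion are defined by restrictions of the input vectors, so encoding lengths do not grow. A densest set is found by submodular minimization and binary search, as in [1]. Finally, the disjoint bases are found by the matroid partition algorithm. All these steps take polynomial time. ∎

### Proof of Corollary 2

For $D=2$, Theorem 1 gives $\lfloor\lambda/4\rfloor-5$ connectors. Hence $c(k)\le4k+20$.

Next, let $D$ be the largest even integer with $D\le\log_2k+2$. Then $D\ge2$ and $2^D>k$. Put $N=k+D^2+4$. Since $D^2+4\le2\cdot2^D$, we have $2^{-D}N\le3$. Therefore
$$(1-2^{-D})N\ \ge\ N-3\ =\ k+D^2+1.$$
Theorem 1 with $\lambda=3N$ now gives
$$c(k)\le3N\le3k+3(\log_2k+2)^2+12.$$

The limit follows from the lower bound $c(k)\ge3k$ of West and Wu [14]. For completeness, here is a direct proof that $c(k)>3(k-1)$, which is enough for the limit.

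Take $S=\mathbb Z_n$ with $n>\max\{k,3\}$. For each $i\in\mathbb Z_n$, add $k-1$ Steiner vertices adjacent to $i$, $i+1$ and $i+2$. Every nontrivial bipartition of $S$ separates at least two of the pairs $\{i,i+1\}$. It therefore splits at least three of the triples $\{i,i+1,i+2\}$. So $S$ is $3(k-1)$-edge-connected.

Every path between two terminals passes through a Steiner vertex. A Steiner vertex has degree $3$, so it lies on at most one path of an edge-disjoint family of such paths. But $k$ connectors need at least $k(n-1)$ paths, and there are only $(k-1)n<k(n-1)$ Steiner vertices. ∎

## References

1. J. Byrka, F. Grandoni and V. Traub. On the bidirected cut relaxation for Steiner forest. arXiv preprint, December 2024.
2. R. Čada, A. Kabela, T. Kaiser and P. Vrána. Packing $T$-connectors in graphs needs more connectivity. arXiv:2308.07218.
3. C. Chekuri and F. B. Shepherd. Approximate integer decompositions for undirected network design problems. *SIAM J. Discrete Math.* 23, 163–177.
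4. M. DeVos, J. McDonald and I. Pivotto. Packing Steiner trees. *J. Combin. Theory Ser. B* 119 (2016), 178–213. arXiv:1307.7621.
5. J. Edmonds. Lehman's switching game and a theorem of Tutte and Nash-Williams. *J. Res. Nat. Bur. Standards* 69B (1965), 73–77.
6. A. Frank, T. Király and M. Kriesell. On decomposing a hypergraph into $k$ connected sub-hypergraphs. *Discrete Appl. Math.* 131 (2003), 373–383.
7. M. Grötschel, L. Lovász and A. Schrijver. *Geometric Algorithms and Combinatorial Optimization*. Springer, 1988.
8. K. Jain. A factor 2 approximation algorithm for the generalized Steiner network problem. *Combinatorica* 21 (2001), 39–60.
9. R. M. Karp, F. T. Leighton, R. L. Rivest, C. D. Thompson, U. V. Vazirani and V. V. Vazirani. Global wire routing in two-dimensional arrays. *Algorithmica* 2 (1987), 113–129.
10. M. Kriesell. Edge-disjoint trees containing some given vertices in a graph. *J. Combin. Theory Ser. B* 88 (2003), 53–65.
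11. L. C. Lau. An approximate max-Steiner-tree-packing min-Steiner-cut theorem. *Combinatorica* 27 (2007), 71–90. See also his PhD thesis, University of Toronto, 2006.
12. A. Linhares, N. Olver, C. Swamy and R. Zenklusen. Approximate multi-matroid intersection via iterative refinement. arXiv:1811.09027.
13. W. Mader. A reduction method for edge-connectivity in graphs. *Ann. Discrete Math.* 3 (1978), 145–164.
14. D. B. West and H. Wu. Packing of Steiner trees and $S$-connectors in graphs. *J. Combin. Theory Ser. B* 102 (2012), 186–205.
15. J. A. Zeng. On the extension theorem for packing Steiner forests. arXiv:2603.16956.
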